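\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,enumitem,hyperref}
\setlist[enumerate]{itemsep=0pt,parsep=0pt,label=(\roman*)}

\def\FF{\mathbb{F}}\def\ZZ{\mathbb{Z}}\def\QQ{\mathbb{Q}}\def\TT{\mathbb{T}}
\def\Qp{\mathbb{Q}_p}\def\Zp{\mathbb{Z}_p}\def\Cp{\mathbb{C}_p}
\def\cO{\mathcal{O}}\def\cK{\mathcal{K}}\def\cM{\mathcal{M}}\def\cN{\mathcal{N}}
\def\cH{\mathcal{H}}\def\cQ{\mathcal{Q}}\def\cF{\mathcal{F}}\def\cP{\mathcal{P}}
\def\fm{\mathfrak{m}}\def\fp{\mathfrak{p}}\def\fq{\mathfrak{q}}\def\fg{\mathfrak{g}}
\def\fX{\mathfrak{X}}\def\fZ{\mathfrak{Z}}\def\fD{\mathfrak{D}}
\def\se{\mathsf{e}}\def\sff{\mathsf{f}}\def\sh{\mathsf{h}}
\def\rbar{\overline{r}}\def\Ainf{A_{\mathrm{inf}}}\def\nsp{\nu^{\mathrm{sp}}}
\def\eqdef{\overset{\mathrm{def}}{=}}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\val}{val}
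\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\newcommand{\dd}[1]{[\![#1]\!]}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{On the multiplicity of the mod $p$ cohomology for $\mathrm{GL}_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $p$ be an odd prime, $F$ a totally real field, $v$ a place above $p$ and $d=[F_v:\Qp]$. The representations of $\GL_2(F_v)$ cut out by an absolutely irreducible Galois representation $\rbar$ in the mod $p$ cohomology of Shimura curves are known to have Gelfand--Kirillov dimension $d$. We compute their multiplicity. If $\rbar$ satisfies the Taylor--Wiles hypothesis and the local deformation rings are formally smooth, it equals $4^dr$, where $r$ is the multiplicity of a classical eigenform, and we obtain the exact characteristic cycle. The field $F_v$ may be ramified, and no genericity is assumed at $v$. At the generic points of the big Hecke algebra we prove the same formula without the Taylor--Wiles and smoothness hypotheses, both for $\GL_2(F_v)$ and for its inner form.
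\end{abstract}

\tableofcontents

\section{Introduction}

Let $p$ be an odd prime. Two numbers measure the size of an admissible smooth mod $p$ representation of a $p$-adic group. The degree of its Hilbert function is the Gelfand--Kirillov dimension, and the leading coefficient gives the multiplicity. For the representations coming from Shimura curves, the dimension is now known in great generality. In this article we determine the multiplicity.

Let $F$ be a totally real field, $v$ any place above $p$, $K\eqdef F_v$ and $d\eqdef[K:\Qp]$. Let $D$ be a quaternion algebra over $F$, split at $v$ and at a single infinite place. Let $\cO$ be a large enough $p$-adic coefficient ring, with uniformizer $\varpi$ and residue field $\FF$. We fix a finite order character $\psi$ of $\mathbb{A}_F^{\infty,\times}/F^\times$, a compact open subgroup $V^v$ of $(D\otimes_F\mathbb{A}_F^{\infty,v})^\times$, and a smooth representation $\sigma$ of $V^v$ on a finite free $\cO$-module on which scalars act by $\psi$. For small $V_v\subseteq\GL_2(K)$, the pair $(\sigma,\psi)$ defines a local system on the quotient $X_{V^vV_v}$ of the Shimura curve by the centre. Let $\rbar:G_F\to\GL_2(\FF)$ be absolutely irreducible and such that
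\begin{equation}\label{Eq pi}
\pi\eqdef\varinjlim_{V_v}\Hom_{G_F}\big(\rbar,H^1_{\text{\'et}}(X_{V^vV_v}\times_F\overline F,\sigma/\varpi)\big)
\end{equation}
is nonzero. Taking $\sigma$ trivial and $\psi$ a Teichm\"uller lift gives all the representations of \cite[Thm.~1.1]{Wan}.

Let $\varpi_K$ be a uniformizer of $K$ and $\Theta\eqdef\left(\begin{smallmatrix}0&1\\\varpi_K&0\end{smallmatrix}\right)$. The group $T\eqdef\exp(p^2\cO_K\Theta)\cong\Zp^d$ has index $p^{2d}$ in the maximal pro-$p$ subgroup of $K(\Theta)^\times/K^\times$. The dual $\pi^\vee$ is finite over $\FF\dd T$, and we define the \textbf{multiplicity} of $\pi$ by
\[
\mu(\pi)\eqdef p^{-2d}\rk_{\FF\dd T}\pi^\vee.
\]
We compare it with the \textbf{classical multiplicity} $r(x)\eqdef\dim(\pi_x^{\infty,v}\otimes\sigma)^{V^v}$ of an automorphic representation $\pi_x$ which lifts $\rbar$ and occurs in the cohomology completed at $v$. Let $S$ be a finite set of places containing those above $p$ and those where $D$, $V^v$, $\sigma$ or $\rbar$ ramifies. For our first theorem we assume:
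\begin{enumerate}
\item $\rbar|_{G_{F(\zeta_p)}}$ is absolutely irreducible, and its projective image is not $\mathrm{PSL}_2(\FF_5)$ if $p=5$;
\item for $w\in S$ prime to $p$, the framed deformation ring of $\rbar|_{G_{F_w}}$ with fixed determinant is formally smooth;
\item for $w\mid p$ different from $v$, the algebra $D_w$ is split, and $(V^v,\sigma)$ has as a factor $\GL_2(\cO_{F_w})$ acting on a lattice in a type whose potentially Barsotti--Tate deformation ring is formally smooth;
\item $H^2(G_K,\mathrm{ad}^0\,\rbar)=0$.
\end{enumerate}
These assumptions hold for the representation $\pi'$ of \cite[\S6]{Wan}. Only (iv) concerns the place $v$. If $K$ is unramified and $p>3$, it excludes only the extensions $0\to\chi\to\rbar|_{G_K}\to\chi\omega\to0$, where $\omega$ is the mod $p$ cyclotomic character.

\begin{theorem}[Theorem \ref{Thm flat}]\label{Intro flat}
Assume (i)--(iv). Then $r\eqdef r(x)$ is independent of $x$, the module $\pi^\vee$ is free over $\FF\dd T$, and
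\[
\mu(\pi)=4^dr.
\]
If $K$ is unramified and $\fm_{K_1}$ is the augmentation ideal of $1+p\mathrm M_2(\cO_K)$, then
\[
\dim_\FF\pi[\fm_{K_1}^n]\sim r\,(2p+2)^d\,\frac{n^d}{d!}\qquad(n\to\infty).
\]
If moreover $p>3$, each of the $2^d$ components of the characteristic cycle of \cite{BHHMS2} has multiplicity $2^dr$.
\end{theorem}

Theorem \ref{Thm flat} gives the characteristic cycle for ramified $K$ as well. We deduce it from a statement which needs none of (i)--(iv). Let $M$ be the completed homology attached to (\ref{Eq pi}) and $\TT$ its Hecke algebra. Let $M'$ be the analogue of $M$ for the definite quaternion algebra which is ramified at $v$ and agrees with $D$ at the other finite places. For a minimal prime $\fp$ of $\TT$, let $r(\fp)$ be the common value of $r(x)$ on the corresponding component. Writing $(-)_T$ for coinvariants, put
\[
\mu(\fp)\eqdef p^{-2d}\dim_{k(\fp)}M_T\otimes_\TT k(\fp),\qquad
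\mu'(\fp)\eqdef p^{-2d}\dim_{k(\fp)}M'_T\otimes_\TT k(\fp).
\]

\begin{theorem}[Theorem \ref{Thm generic}]\label{Intro generic}
For any $\pi$ as in (\ref{Eq pi}) and any minimal prime $\fp$ of $\TT$, we have
\[
\mu(\fp)=\mu'(\fp)=4^dr(\fp).
\]
In particular $\mu(\pi)\geq4^dr(\fp)$ and $\dim_{\GL_2(K)}(\pi)=d$.
\end{theorem}

For unramified $K$ and generic $\rbar$, the equality $\dim_{\GL_2(K)}(\pi)=d$ is due to \cite{BHHMS1}, \cite{HW} and \cite{Wan}; see \cite{DL} for inner forms. In general it follows from the work of Sorgdrager \cite{Sor1}, \cite{Sor2} and Zhao \cite{Zha}, as recalled in \cite{DLLM}. The torus $T$ and the finiteness of $\mu(\pi)$ come from \cite{Zha}. Beyond $K=\Qp$, the multiplicity was to our knowledge available only for unramified $K$ and generic $\rbar$, where it follows from the description of $\gr(\pi^\vee)$ in \cite{BHHMS2}, \cite{BHHMS3}. We use neither this description nor any explicit deformation ring at $v$. We do not treat $p=2$, and without (i)--(iv) we obtain only an inequality for $\pi$ itself.

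Like Sorgdrager, we start from the identity between Casimir operators and Sen discriminants \cite{DPS} and take principal symbols. We use it to construct $2d$ Hecke operators with prescribed symbols. An irreducibility property of these symbols gives $\mu(\fp)\geq4^dr(\fp)$. The upper bound comes from the maximum principle. On the locus where two Hodge--Tate weights differ by $2l+1$, partially algebraic vectors are defined by differential operators of logarithmic growth of order $l+1$. Such vectors occur only at zeros of the Fontaine operator, which has order at most $4l+3$. Letting $l\to\infty$ produces one factor $4$ for each embedding of $K$. The use of the Fontaine operator in completed cohomology goes back to Pan \cite{Pan}.

\subsection*{Organization of the article}

In \S\ref{Sec Pre}, we set up filtrations on Iwasawa algebras and recall completed homology. In \S\ref{Sec Sen}, we prove two estimates in $p$-adic Hodge theory. In \S\ref{Sec Symbols}, we construct the Hecke operators with prescribed symbols. In \S\ref{Sec Lower} and \S\ref{Sec Upper}, we bound the multiplicity from below and from above. In \S\ref{Sec Global}, we deduce Theorems \ref{Intro flat} and \ref{Intro generic}.

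\subsection*{Notation}

Let $e$ be the ramification index of $K$, $f$ its residue degree and $k_K$ its residue field. We normalize $\val(p)=1$. We put $E\eqdef\cO[1/p]$, which we enlarge when convenient, and $\Sigma\eqdef\Hom_{\Qp}(K,E)$. The completed maximal unramified extension of $E$ is $\breve E$, with ring of integers $\breve\cO$. The cyclotomic character is $\varepsilon$. The \textbf{symbol} of an element of a filtered module is its leading term in the associated graded module.

\section{Preliminaries}\label{Sec Pre}

In this section, we compute the symbols of the Casimir operators and recall the properties of completed homology. The computation follows \cite[\S6]{Sor1}, with different weights.

Let $\mathcal D$ be a quaternion algebra over $K$. It has generators $\Theta,\iota$ with $\Theta^2=\varpi_K$, $\iota^2=\epsilon\in\cO_K^\times$ and $\iota\Theta=-\Theta\iota$. In the split case we take $\Theta=E_{12}+\varpi_KE_{21}$ and $\iota=\mathrm{diag}(1,-1)$. Put
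\[
H\eqdef\exp\big(p^2(\cO_K\Theta\oplus\cO_K\iota\Theta\oplus\cO_K\varpi_K\iota)\big)\supseteq T=\exp(p^2\cO_K\Theta),\qquad\Lambda\eqdef\cO\dd H.
\]
The group $H$ is uniform and $[H,H]\subseteq H^{p^2}$. A \textbf{weight system} is an ordered basis $g_1,\dots,g_{3d}$ of $H$ with positive rational weights $w_i$ such that $2\max w_i<p^2\min w_i$. For $t>0$ put
\[
\nu_t\Big(\sum_\alpha c_\alpha\prod_i(g_i-1)^{\alpha_i}\Big)\eqdef\min_\alpha\Big(\val(c_\alpha)+t\sum_i\alpha_iw_i\Big).
\]

\begin{lemma}
For small $t$, the function $\nu_t$ is a valuation on $\Lambda$. Its graded ring is the commutative polynomial ring over $\FF$ on the symbols of $\varpi$ and of the $g_i-1$.
\end{lemma}

\begin{proof}
Filter $\Lambda$ by the weights of words in $\varpi$ and the $g_i-1$. For $g\in H$, the element $g^{p^2}-1$ has weight at least $\min(1,p^2t\min w_i)>2t\max w_i$. So the graded ring is a quotient of the stated polynomial ring. The filtration is linearly equivalent to the one by powers of the maximal ideal, so this quotient has dimension $3d+1$ and is the whole ring. The lemma follows.
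\end{proof}

We always take $t$ small. Modulo $\varpi$ we get a filtration of $\FF\dd H$ which is independent of $t$ up to scaling. Let $\Lambda_t$ be the completion of $\Lambda[1/p]$ for $\nu_t$. Then $\varprojlim\Lambda_t$ is the algebra of locally analytic distributions on $H$. It contains $\fg\eqdef\mathrm{Lie}(H)\otimes_{\Qp}E=\bigoplus_{\tau\in\Sigma}\fg_\tau$. Write $X_\tau$ for the $\tau$-component of $X$. The Casimir operator
\[
\Delta_\tau\eqdef1+\tau(\varpi_K)^{-1}\Theta_\tau^2-\tau(\epsilon\varpi_K)^{-1}(\iota\Theta)_\tau^2+\tau(\epsilon)^{-1}\iota_\tau^2
\]
acts by $k^2$ on the irreducible representation of $\fg_\tau$ of dimension $k$. We fix an $\mathfrak{sl}_2$-triple $\se_\tau,\sh_\tau,\sff_\tau$ in $\fg_\tau$ with $\sh_\tau\in E\Theta_\tau$, so that $\Delta_\tau=(\sh_\tau+1)^2+4\sff_\tau\se_\tau$. Let $\alpha_\tau$ be the character by which $T$ acts on $\se_\tau$.

Fix a strictly convex function $w:\frac1{2e}\ZZ\to\QQ_{>0}$ with $w(u+1)=pw(u)$, for instance an approximation of $p^u$, and a small rational $\delta>0$. Let $\xi$ run over a $\Zp$-basis of $W(k_K)$, with trace-dual basis $\xi^*$. Let $\beta$ run over the elements $p^2\xi\varpi_K^i$ with $0\leq i<e$, and put $u=\val\beta$. We use two weight systems, each made of three families $\exp(\beta X)$. The second one exists only in the split case.
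\[
\begin{array}{c|c|c}
&X&\text{weights}\\\hline
\text{(A)}&\Theta,\ \ \iota\Theta,\ \ \varpi_K\iota&w(u+\frac1{2e}),\ \ w(u+\frac1{2e}),\ \ w(u+\frac1e)\\[2pt]
\text{(B)}&E_{12},\ \ \varpi_KE_{21},\ \ \varpi_K\iota&(1+\delta)w(u),\ \ (1-\delta)w(u+\frac1e),\ \ w(u+\frac1e)
\end{array}
\]
For $j=(\bar\tau,i)\in\Hom(k_K,\FF)\times\{0,\dots,e-1\}$, choose $\tau\in\Sigma$ lifting $\bar\tau$. Let $x_j,y_j,z_j$ be the symbols of $\sum_\xi\tau(\xi^*)(\exp(p^2\xi\varpi_K^iX)-1)$ for the three values of $X$. Then $\gr\FF\dd H=\FF[x,y,z]$. Put
\[
\begin{array}{lll}
\text{(A)}&Q_j\eqdef x_j^2-\bar\tau(\epsilon)^{-1}y_j^2,&Q_j'\eqdef\bar\tau(\epsilon)^{-1}z_j^2;\\[2pt]
\text{(B)}&Q_j\eqdef4x_jy_j,&Q_j'\eqdef z_j^2+c_jx_j^+y_j.
\end{array}
\]
Here $x_j^+$ is $x_{\bar\tau,i+1}$ if $i<e-1$ and $(x_{\bar\tau^{1/p},0})^p$ if $i=e-1$, and $c_j\in\FF^\times$ is given by the next lemma. In both cases $(Q_j,Q'_j)_j$ is a regular sequence, since its zero locus has dimension $d$.

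\begin{lemma}\label{Lem Casimir}
There are $c_j\in\FF^\times$ and $\gamma_j,\gamma'_j\in E^\times$, the latter independent of $\mathcal D$ and of the system, with the following property. Let $(Q,\gamma)$ be $(Q_j,\gamma_j)$ or $(Q'_j,\gamma'_j)$. There is a nonempty open interval $I$ such that $p^{2n}\gamma^{-1}\Delta_\tau$ has $\nu_t$-symbol $Q^{p^n}$ whenever $n$ is a large multiple of $f$ and $p^nt\in I$.
\end{lemma}

\begin{proof}
Let $(d_i)$ be the basis dual to $(\varpi_K^i)$ for the trace to $W(k_K)[1/p]$. Then $\val(d_i)=\val(d_0)-i/e$ and
\[
X_\tau=\sum_\beta\tau(p^{-2}\xi^*d_i)\log\exp(\beta X).
\]
In the series $\log g$, only the terms $(g-1)^{p^n}/p^n$ can dominate. If the family of $X$ has weights $\omega(u)$, the term indexed by $(\beta,n)$ has valuation $\val(d_0)+t\omega(u+n)-(u+n)$. If this is minimal for a single value of $u+n$ and $f\mid n$, then $X_\tau$ has the symbol of $\tau(d_i)p^{-n-2}$ times $x_j^{p^n}$, $y_j^{p^n}$ or $z_j^{p^n}$.

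Put $\phi_t(u)\eqdef tw(u)-u$. It is strictly convex, and $\phi_{t/p}(u+1)=\phi_t(u)-1$. In system (A), the two middle terms of $\Delta_\tau$ have valuation $2\val(d_0)+2\min\phi_t$, with the minimum taken over $\frac1{2e}+\frac1e\ZZ$. The same holds for the last term with the minimum over $\frac1e\ZZ$. Each point of $\frac1{2e}\ZZ$ is the unique minimizer of $\phi_t$ for $t$ in some open interval. This gives the result, with $\gamma_j=p^{-4}\tau(d_i^2/\varpi_K)$ and $\gamma'_j=\gamma_j/\tau(\varpi_K)$.

In system (B), write $\Delta_\tau=1+\iota_\tau^2+2(E_{12,\tau}E_{21,\tau}+E_{21,\tau}E_{12,\tau})$. The valuations of $E_{12,\tau}$, $E_{21,\tau}$, $\iota_\tau$ are $\val(d_0)$ plus the minima over $\frac1e\ZZ$ of $\phi_{(1+\delta)t}$, $\phi_{(1-\delta)t}$, $\phi_t$ respectively. If $\phi_t$ has a unique minimizer and $\delta$ is small, the three minimizers agree. The two quadratic terms then have the same valuation, and we get $Q'_j$. If $\phi_t$ has two minimizers $u$ and $u+\frac1e$, the first two minima are attained at $u$ and at $u+\frac1e$. Their sum is less than $2\min\phi_t$, and we get $Q_j$.
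\end{proof}

Let $M$ be the $\cO$-dual of the part fixed by a complex conjugation in the completed cohomology of the tower $(X_{V^vV_v})_{V_v}$ with coefficients in $\sigma$, localized at $\rbar$. Let $M'$ be the dual of the localized completed $H^0$ for the definite algebra of the introduction. Let $(\TT,\fm)$ be the completed Hecke algebra of $M$ away from $S$, and $\fX$ the rigid generic fibre of $\mathrm{Spf}\,\TT$. We use the letters $H,\Lambda$ for both groups. The following facts are standard; see \cite{Eme} and \cite[\S4]{BDJ}.

\begin{enumerate}[label=(P\arabic*)]
\item As $H$ is torsion-free and $\rbar$ is irreducible, $M$ and $M'$ are finite free over $\Lambda$, say of ranks $N$ and $N'$. We have $M/\fm M\cong\pi^\vee$.
\item The ring $\TT$ is reduced and Noetherian, and acts on $M'$ by the Jacquet--Langlands correspondence. It carries a deformation of $\rbar$, whose restriction to $G_K$ we denote by $\rho$.
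\item For $l\in\ZZ_{\geq0}^\Sigma$ put $V_l\eqdef\bigotimes_\tau(\Sym^{2l_\tau}\otimes\det^{-l_\tau})$. After extending scalars, the locally $V_l$-algebraic vectors in the dual of $M\oplus M'$ are
\[
\bigoplus_x\big((\pi_{x,v}\oplus\pi'_{x,v})\otimes V_l\big)^{\oplus r(x)}.
\]
Here $x$ runs over the \textbf{classical points} of weight $l$ in $\fX$, the representation $\pi_{x,v}$ is generic, and $\pi'_{x,v}$ is its Jacquet--Langlands transfer or $0$. Moreover $\rho_x$ is de Rham, and its $\tau$-Hodge--Tate weights differ by $2l_\tau+1$.
\item The number $r(x)$ is constant on the classical points of each irreducible component of $\Spec\TT$. Indeed, at each place other than $v$ the inertial type is constant on the component (by \cite{Kis} above $p$). So is the rank of the monodromy operator at points where the local factor is generic. These data determine the restriction of that factor to a maximal compact subgroup.
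\end{enumerate}

Let $s_\tau\in\cO(\fX)$ be the discriminant of the $\tau$-Sen polynomial of $\rho$. Put $M_t\eqdef\Lambda_t\otimes_\Lambda M$, and define $M'_t$ similarly. The next lemma is a case of \cite{DPS}.

\begin{lemma}\label{Lem DPS}
The ring $\cO(\fX)$ acts on $M_t$ and $M'_t$, and $s_\tau$ acts as $\Delta_\tau$.
\end{lemma}

\begin{proof}
A power of $\fm$ acts by matrices over the maximal ideal of $\Lambda$. Hence $\cO(\fX)$ acts by matrices of locally analytic distributions. By (P3), the matrices of $s_\tau$ and $\Delta_\tau$ agree on locally algebraic functions, and these are dense in the locally analytic ones.
\end{proof}

\begin{lemma}\label{Lem JL}
We have $N=N'$.
\end{lemma}

\begin{proof}
Let $m=4e+1$ and $U^m=1+\Theta^m\cO_K[\iota,\Theta]$, which is the product of $H$ and a central subgroup. Let $\chi$ be the character of $U^m$ attached to the ramified simple stratum with element $\Theta^{1-2m}$. By freeness, $N$ is the dimension of the $\chi|_H$-eigenspace in the dual of $M[1/p]$, and similarly for $N'$. Twist $\pi_{x,v}$ so that its central character is trivial on $1+\varpi_K\cO_K$. An irreducible representation of either group which contains $\chi$ is induced from a character of $K(\Theta)^\times U^m$, and contains $\chi$ exactly once. The Jacquet--Langlands correspondence matches these representations \cite[\S\S15, 56]{BH}. We conclude by (P3).
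\end{proof}

\section{Two estimates in $p$-adic Hodge theory}\label{Sec Sen}

In this section, we study the Sen discriminant and the Fontaine operator near the boundary of $\fX$. The results are Proposition \ref{Prop Sen} and Proposition \ref{Prop Fontaine}.

Choose a surjection $\cO\dd{X_1,\dots,X_h}\to\TT$. Inertia has $p$-cohomological dimension $1$, so $\rho|_{I_K}$ lifts to $\cO\dd X$. Therefore $s_\tau$ is the restriction of a series $s=\sum c_\alpha X^\alpha\in\breve E\dd X$ converging on the open unit polydisc, namely the Sen discriminant of the lift.

\begin{proposition}\label{Prop Sen}
Let $\gamma\in E^\times$ and $\eta,\Gamma>0$. There is an integer $B$ such that, for every $m$ and all $n$ large in terms of $m$, we can write
\[
p^{2n}\gamma^{-1}s=\sum_{|i|\leq B}\varpi^ib_i^{p^m}+s',\qquad b_i\in\breve\cO[X],
\]
where $s'=\sum c'_\alpha X^\alpha$ satisfies $\val(c'_\alpha)+\eta p^{-n}|\alpha|\geq\Gamma$ for all $\alpha$.
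\end{proposition}

\begin{proof}
Put $\partial_i=X_i\,\partial/\partial X_i$. We first find a constant $C_0$ such that
\begin{equation}\label{Eq derivative}
|\partial_is|\leq C_0|s|^{1/2}
\end{equation}
for the Gauss norm of any polyradius in $(0,1)^h$. By continuity we may assume that $p$ and the radii are multiplicatively independent, and we may assume $s\neq0$. Let $E'$ be the quadratic extension of $\breve E$. The completion $\cH$ of $E'[X_1^{\pm1/2},\dots,X_h^{\pm1/2}]$ is a field in which $s$ is a square, and $\cH\widehat\otimes_{E'}\Cp$ is again a field. So the Sen operator has distinct eigenvalues $\lambda_1,\lambda_2\in\cH$.

By Sen theory \cite[\S4.1]{BC}, there is an eigenvector over $\cH\widehat\otimes\Cp$ on which an open subgroup of $G_{E'}$ acts by $\exp(\lambda_1\log\varepsilon)$. The whole group $G_{E'}$ preserves the line it spans, and acts on it by a cocycle $c$. We have $|c|=1$, because the action is isometric. Hence $\partial_ic/c$ is an additive cocycle of norm at most $1$, equal to $\partial_i\lambda_1\cdot\log\varepsilon$ on an open subgroup. By Tate \cite{Tat}, $H^1(G_{E'},\Cp)=E'\log\varepsilon$. As this space is finite-dimensional, the map to it from the Banach space of continuous cocycles is bounded, say by $C_0$. Applying this to each Laurent coefficient gives $|\partial_i\lambda_1|\leq C_0$. The same holds for $\lambda_2$, and (\ref{Eq derivative}) follows from $s=(\lambda_1-\lambda_2)^2$.

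Now let all the radii be $p^{-t}$, and put $\Phi(t)=|s|_t^{-1/2}$. Suppose that a monomial $X^\alpha\neq1$ dominates at $t$. Choosing $i$ with $\alpha_i\neq0$ in (\ref{Eq derivative}) gives $\Phi(t)\geq1/(C_0|\alpha|)$. So $\Phi'(t)=\frac12|\alpha|\log p\cdot\Phi(t)$ is bounded below by a positive constant. Nonconstant monomials then dominate at all smaller $t$, and integrating from $0$ gives $|s|_t=O(t^{-2})$. By (\ref{Eq derivative}) we also get $|\partial_is|_t=O(t^{-1})$. Taking $t=1/|\alpha|$ yields
\[
|c_\alpha|=O(|\alpha|^2),\qquad|\alpha_ic_\alpha|=O(|\alpha|).
\]

Put into $s'$ all the terms of $p^{2n}\gamma^{-1}s$ which satisfy the required inequality. By the first bound, the remaining terms have $|\alpha|=O(p^n)$ and bounded coefficients. By the second, they have $\val(\alpha_i)\geq n-O(1)$ for all $i$. Their sum is therefore $\varpi^{-B}g(X^{p^{n-c}})$ with $g\in\breve\cO[X]$, where $B$ and $c$ are independent of $n$. We may assume $\val(\varpi^B)\geq\Gamma$. Since the residue field is perfect, we can write $g(X^{p^m})=g_0(X)^{p^m}+\varpi g_1(X)$. Applying this identity $2B+1$ times proves the proposition for $n-c\geq(2B+1)m$.
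\end{proof}

Let $\fX^{(n)}\subseteq\fX$ be the affinoid where $|\fm|\leq p^{-1/p^n}$. A function on a closed subspace of $\fX$ has \textbf{order $\leq\omega$} if it is $O(p^{n\omega})$ on $\fX^{(n)}$. For $k$ odd and positive, let $\fX_{\tau,k}$ be the reduced subspace $s_\tau=k^2$.

\begin{proposition}\label{Prop Fontaine}
There is a matrix $\cN_{\tau,k}$ of analytic functions of order $\leq2k+1$ on $\fX_{\tau,k}\widehat\otimes\Cp$, whose zero locus is defined over $E$ and is locally given by one equation. A closed point of $\bigcap_\tau\fX_{\tau,k_\tau}$ is de Rham if and only if all the $\cN_{\tau,k_\tau}$ vanish there.
\end{proposition}

\begin{proof}
Since $\det\rho$ has constant Sen weights, after a cyclotomic twist the $\tau$-Sen weights on $\fX_{\tau,k}$ are $0$ and $k$. Let $V=\mathrm{Ind}_{G_K}^{G_{\Qp}}\rho$. Let $X\in\Ainf$ be the cyclotomic variable and $\mathbf t=\log(1+X)$.

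We need the theorem of Cherbonnier--Colmez \cite{CC} with $\fm$ in place of $p$, for which see also \cite{Bel}. We recall how it is obtained. Let $\widetilde R$ be the $X$-adic completion of $(\TT\otimes_{\Zp}\Ainf)[\fm/X^c]$. Let $R_a$ be the analogous ring with $\Zp\dd{\varphi^{-a}X}$ in place of $\Ainf$. We have equivariantly
\[
\widetilde R/X^c\cong\bigoplus_{i\geq0}\fm^i/\fm^{i+1}\otimes_{\FF_p}X^{-ci}\cO_{\Cp^\flat}/X^{c-ci}\cO_{\Cp^\flat}.
\]
By successive approximation, the Tate--Sen axioms for $\Cp^\flat$ therefore imply those for $\widetilde R[1/X]$, with constants independent of $c\gg0$. Lift a basis of the $(\varphi,\Gamma)$-module of $V/\fm$ to $V\otimes\widetilde R[1/X]$. For $a$ and $c$ large, the resulting cocycle is as close to $1$ as we wish on $G_{\Qp(\zeta_{p^a})}$. Tate--Sen descent (\cite[\S3.2]{BC}, or \cite[\S4]{Por} for Tate rings) then gives a basis $\mathbf v$ of $V\otimes\widetilde R[1/X]$ which is fixed by $\ker\varepsilon$, and whose $R_a$-span $\mathbf D$ is stable under an open subgroup. For $\gamma$ with $\varepsilon(\gamma)\neq1$ close enough to $1$, we get
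\begin{equation}\label{Eq gamma}
(\gamma-1)^j\mathbf D\subseteq X^j\mathbf D\qquad(j\geq0).
\end{equation}

Give $B_{\mathrm{dR}}^+/\mathbf t^{k+1}$ the norm whose unit ball is the image of $\Ainf$. Put $X_m=\varphi^{-m}X$. In $\Ainf$ we have $X_m^{p^m}\in(p,\ker\theta)$ and $p\in(X_m^{p^{m-1}},\ker\theta)$. Hence, uniformly in $m$ and $j\geq0$,
\[
|X_m^j|=O(p^{-j/p^m}),\qquad|X_m^{-j}|=O(p^{(k+1)j/p^{m-1}}).
\]
Take $m=n+c'$, with $c'$ large and independent of $n$. Then $\varphi^{-m}$ maps $\widetilde R[1/X]$ to $\cO(\fX^{(n)})\widehat\otimes B_{\mathrm{dR}}^+/\mathbf t^{k+1}$. The image of $X^{-1}$ is bounded, and that of $X^j\widetilde R$ is $O(p^{-j/p^m})$, uniformly in $n$. In particular $\varphi^{-m}\mathbf v$ differs from a basis of $V$ by a matrix which is uniformly bounded together with its inverse. At each closed point it generates Fontaine's module $D^+_{\mathrm{dif}}/\mathbf t^{k+1}$, with connection $\nabla=\log\gamma/\log\varepsilon(\gamma)$.

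Let $P=\prod_{i=0}^{2k}(\nabla-i)$. Over $\fX_{\tau,k}$, the eigenvalues of $\nabla$ on the $\tau$-component of $D^+_{\mathrm{dif}}/\mathbf t^{k+1}$ are $0,\dots,k$ and $k,\dots,2k$. Only $k$ is repeated. So $P$ induces on this component a map $D_{\mathrm{Sen}}\to\mathbf t^kD_{\mathrm{Sen}}$ from the line of weight $k$ to $\mathbf t^k$ times the line of weight $0$. It vanishes exactly when $\nabla$ is semisimple, and semisimplicity for all $\tau$ is the de Rham condition \cite{Fon}. Let $\cN_{\tau,k}$ be the matrix of its $\Cp$-linear extension in a basis of $V$. It is intrinsic at closed points, so it glues as $n$ varies, and its zero locus descends to $E$.

Finally, $P=\sum_ja_j(\gamma-1)^j$ with $|a_j|=O(j^{2k+1})$. By (\ref{Eq gamma}), the norm of $\cN_{\tau,k}$ on $\fX^{(n)}$ is $O(\max_jj^{2k+1}p^{-j/p^m})=O(p^{(2k+1)n})$.
\end{proof}

\section{Symbols of Hecke operators}\label{Sec Symbols}

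In this section, we show that $M$ is finite free over a power series ring generated by $T$ and $2d$ Hecke operators.

\begin{proposition}\label{Prop symbols}
After enlarging $E$, there are a power $q$ of $p$ and elements $b_j,b'_j\in\fm$ with the following property. Their matrices on $M/\varpi$, for both (A) and (B), and on $M'/\varpi$, for (A), have as symbols the scalar matrices $Q_j^q$ and $Q_j'^q$.
\end{proposition}

\begin{proof}
Extend scalars to $\breve\cO$, and fix one of the three cases. For an $N\times N$ matrix $Y$ put $\nsp_t(Y)\eqdef\lim\nu_t(Y^i)/i$. On a commutative algebra of matrices, $\nsp_t$ is the valuation attached to an ultrametric seminorm.

We claim that if $Y$ has entries in $\Lambda$, then
\begin{equation}\label{Eq rational}
\nsp_t(Y)\in\tfrac1{N!}\val(\varpi)\ZZ+t\QQ\quad\text{or}\quad\nsp_t(Y)=\infty.
\end{equation}
The valuation $\nu_t$ extends to the skew field of fractions of $\Lambda$. Over this field, $Y$ is conjugate to a block triangular matrix with cyclic diagonal blocks, and $\nsp_t(Y)$ is the minimum over the blocks. On a block, write $Y^hv=\sum_{i=1}^ha_iY^{h-i}v$ and let $\lambda=\min_i\nu_t(a_i)/i$. If $\lambda<\infty$, give the basis vector $Y^iv$ the valuation $i\lambda$. Then $Y$ raises valuations by at least $\lambda$, and the induced graded map is not nilpotent. So the block contributes $\lambda$, which proves the claim.

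Let $(Q,\gamma,I)$ be as in Lemma \ref{Lem Casimir}. Fix an irrational $t_0\in I$, and put $t=t_0p^{-n}$ with $n$ a large multiple of $f$. By Lemma \ref{Lem DPS}, $Y\eqdef p^{2n}\gamma^{-1}s_\tau$ acts by a scalar matrix with symbol $Q^{p^n}$. It has valuation $\lambda\eqdef t_0\deg Q$. There is an $\eta>0$ such that $\nsp_t(X_i)\geq\eta p^{-n}$ for all $i$ and $n$. Apply Proposition \ref{Prop Sen} with $\Gamma>\lambda$ and $p^m>2B\cdot N!$. We get
\[
\nsp_t\Big(Y-\sum_{|i|\leq B}\varpi^ib_i^{p^m}\Big)>\lambda.
\]
By (\ref{Eq rational}), the finite values among the $\nsp_t(\varpi^ib_i^{p^m})$ are pairwise distinct modulo $t\QQ$, and only the one with $i=0$ can lie in $t\QQ$. Their minimum is $\lambda\in t\QQ$. Therefore $Z\eqdef b_0^{p^m}-Y$ satisfies $\nsp_t(Z)>\lambda$.

The matrices $Y$ and $Z$ commute, and $\nu_t(Z^i)-i\lambda-\val(i)\to\infty$. The binomial formula then shows that $b_0^{p^{m+a}}$ has the same $\nu_t$-symbol as $Y^{p^a}$ for $a$ large. This symbol is $Q^{p^{n+a}}$ and does not involve $\varpi$, so it is also the symbol modulo $\varpi$.

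The parameters $\eta,\Gamma,m,n,a$ can be chosen for the three cases at once, and $b_0$ is then the same in all of them. Taking further $p$-th powers makes the exponent independent of $Q$. The property obtained depends only on a class modulo a power of $\fm$, so it holds over a finite extension of $E$.
\end{proof}

Put $A\eqdef\cO\dd{b_j,b'_j}$, a power series ring in $2d$ variables mapping to $\TT$. For small $t$, the symbols in Proposition \ref{Prop symbols} are also the $\nu_t$-symbols. We give $A$ the Gauss valuation in which $b_j$ and $b'_j$ have valuations $t\deg Q_j^q$ and $t\deg Q_j'^q$. Let $\fD$ be the open polydisc attached to $A$, and $\fD_t$ the closed polydisc attached to this valuation in system (A).

In system (A), the $x_j$ generate $\gr\FF\dd T$, and $\FF[x,y,z]$ is free of rank $(2q)^{2d}$ over $\FF[Q_j^q,Q_j'^q,x_j]$. Lifting a monomial basis, we see that $M$ is free of rank $(2q)^{2d}N$ over $A\dd T$. This basis is also an orthogonal basis of $M_t$ over the completion of $A\dd T[1/p]$. The same holds for $M'$.

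\begin{corollary}\label{Cor finite}
The ring $\TT$ is finite and torsion-free over $A$. Let $\fp$ be a minimal prime of $\TT$, and put $\deg\fp\eqdef[k(\fp):\Frac A]$. Then $M$ has generic rank $p^{2d}\mu(\fp)$ over $(\TT/\fp)\dd T$, and
\begin{equation}\label{Eq rank}
p^{2d}\mu(\fp)\deg\fp=(2q)^{2d}\rk_\Lambda M[\fp].
\end{equation}
The same holds for $M'$ and $\mu'(\fp)$. In particular,
\begin{equation}\label{Eq total}
\sum_\fp\mu(\fp)\deg\fp=\sum_\fp\mu'(\fp)\deg\fp.
\end{equation}
\end{corollary}

\begin{proof}
Let $a$ be an endomorphism of $M$ commuting with $A$ and $H$. The operator $\se_\tau$ is injective on $M_t$, commutes with $a$ and $A$, and is semilinear for the twist of $\cO\dd T$ by $\alpha_\tau^{-1}$. So the characteristic polynomial of $a$ over $A\dd T$ is invariant under these twists. The products of powers of the $\alpha_\tau$ are Zariski dense in $\Spec\cO\dd T$, so this polynomial has coefficients in $A$. Thus $a$ is integral over $A$. This gives the first assertion.

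The module $M\otimes_A\Frac A$ is the direct sum of the $M[\fp]\otimes_A\Frac A$. These are projective over the domain $A\dd T\otimes_A\Frac A$, so their ranks can be computed at the trivial character of $T$. Hence the left side of (\ref{Eq rank}) is $\rk_{A\dd T}M[\fp]$. Passing to the graded module for $\nu_t$ shows that this rank equals the right side. Summing over $\fp$ and using Lemma \ref{Lem JL} gives (\ref{Eq total}).
\end{proof}

\section{A lower bound of the multiplicity}\label{Sec Lower}

In this section, we use system (B). Its advantage is that the generic fibre of $(Q_j,Q'_j)_j$ is geometrically irreducible.

\begin{proposition}\label{Prop lower}
For each minimal prime $\fp$ of $\TT$ we have $\mu(\fp)\geq4^dr(\fp)$.
\end{proposition}

\begin{proof}
Classical points are Zariski dense in $\Spec\TT$, by (P3) and the density of locally algebraic functions. Choose one, $x_0$, which lies on $V(\fp)$ and is a smooth point of $\Spec\TT[1/p]$. The Hecke algebra of $(V^v,\sigma)$ acts irreducibly on $(\pi_{x_0}^{\infty,v}\otimes\sigma)^{V^v}$. So it contains an operator $\theta$ which preserves $M$ and has $r(\fp)$ distinct eigenvalues on this space.

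By the proof of Corollary \ref{Cor finite}, $\theta$ is integral over $A$. The local ring at $x_0$ is normal, so it contains the coefficients of the minimal polynomial of $\theta$ over $k(\fp)$. As $M$ is torsion-free over $A$, this polynomial kills the localization of $M$ at $x_0$. It therefore has at least $r(\fp)$ distinct roots. The semisimple part of $\theta$ thus generates over $k(\fp)$ an \'etale $\Frac A$-algebra $\mathcal E$ of degree at least $r(\fp)\deg\fp$. This algebra acts faithfully on $M[\fp]\otimes_A\Frac A$ and commutes with $\GL_2(K)$.

Fix a small rational $t$, so that $\nu_t$ is discrete. Let $\cQ$ be the completed skew field of fractions of $\Lambda$. Let $U_0=\exp(\cO_KE_{12})$ and $U=U_0^{p^2}\subseteq H$. Let $\Omega\subseteq\cH$ be the completed fraction fields of $A\subseteq A\dd U$. By Proposition \ref{Prop symbols}, $\cQ\otimes_\Lambda M$ is a normed vector space over $\cH$. Write $\mathcal E\otimes\Omega=\prod_i\Omega_i$ as a product of fields. Correspondingly $\cQ\otimes_\Lambda M[\fp]=\bigoplus_iW_i$.

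Each $W_i$ is nonzero. Indeed, $M$ has an orthogonal topological $A$-basis, obtained by lifting a monomial basis of $\FF[x,y,z]$ over $\FF[Q_j^q,Q_j'^q]$. Its coordinate functionals are bounded, so $M\otimes_A\Omega\to\cQ\otimes_\Lambda M$ is injective.

The ring $\cH_i\eqdef\Omega_i\otimes_\Omega\cH$ is a field, whose graded ring is obtained from $\gr\Omega_i$ by adjoining the indeterminates $x_j$ and inverting homogeneous elements. Put $m_i\eqdef\dim_{\cH_i}W_i\geq1$. Since $\FF(x,y,z)$ has degree $2^dq^{2d}$ over $\FF(Q_j^q,Q_j'^q,x_j)$, we have
\begin{equation}\label{Eq mi}
2^dq^{2d}\rk_\Lambda M[\fp]=\sum_im_i[\Omega_i:\Omega].
\end{equation}

We claim that $p^{2d}\mid m_i$. Conjugation by $\exp(aE_{12})\in U_0$ fixes $E_{12}$, sends $\iota$ to $\iota-2aE_{12}$, and sends $E_{21}$ to $E_{21}+a\iota-a^2E_{12}$. It only adds terms of larger weight, so it preserves $\nu_t$. Hence $U_0$ acts on $W_i$, commuting with $\cH_i$. The ring $\cH_i\otimes_{\cO\dd U}\cO\dd{U_0}$ is a field of degree $p^{2d}$ over $\cH_i$, because on graded rings it adjoins the $p^2$-th roots of the $x_j$. This proves the claim.

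We claim that $2^d\mid m_i$. Replace the norm of $W_i$ by the equivalent norm $\sup_{a\in\Omega_i^\times}\|av\|/|a|$. It is multiplicative for both $\cQ$ and $\cH_i$, and $b_j,b_j'$ still act on $\gr W_i$ as $Q_j^q,Q_j'^q$. Let $\kappa$ be an algebraic closure of $\Frac(\gr\Omega_i)$. Then $\gr W_i$ gives a $\kappa(x)$-vector space of dimension $m_i$, with commuting operators $y_j,z_j$ such that $Q_j^q$ and $Q_j'^q$ act by elements of $\kappa^\times$. Each composition factor is a vector space over a field containing square roots of the $d$ elements
\[
a_j-a'_jx_j^+/x_j\qquad(a_j,a_j'\in\kappa^\times).
\]
These elements are independent in $\kappa(x)^\times$ modulo squares. For $d>1$, their numerators are irreducible binomials, no two of which are proportional. For $d=1$, the element is $a-a'x^{p-1}$, which has simple roots. This proves the claim.

Thus $m_i\geq2^dp^{2d}$, and (\ref{Eq mi}) gives $q^{2d}\rk_\Lambda M[\fp]\geq p^{2d}r(\fp)\deg\fp$. We conclude by (\ref{Eq rank}).
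\end{proof}

\section{An upper bound of the multiplicity}\label{Sec Upper}

In this section, we use system (A) and treat $M$ and $M'$ together. We pass from a component of $\fX$ to a classical point in $d$ steps, and show that a certain rank drops by a factor of at most $4$ at each step. The result is Proposition \ref{Prop upper}. Irreducible components of rigid spaces are taken over $\Cp$.

\begin{lemma}\label{Lem dim}
Let $x$ be a classical point of weight $l$, put $k_\tau=2l_\tau+1$, and let $Y$ be an irreducible closed subspace of $\fX$ through $x$. Suppose that $Y\subseteq\fX_{\tau,k_\tau}$ for $m_1$ embeddings $\tau$, and that $\cN_{\tau,k_\tau}$ vanishes on $Y$ for $m_2$ of them. Then $\dim Y\leq2d-m_1-m_2$.
\end{lemma}

\begin{proof}
By Proposition \ref{Prop Fontaine} and Krull's theorem, it suffices to show that the de Rham locus with these weights is discrete. Otherwise it has uncountably many closed points, so infinitely many of them become semistable over the same extension of $K$. By \cite{Kis}, there is then a prime $\fq$ of $\TT$ with $\dim(\TT/\fq)[1/p]\geq1$ on which all the $s_\tau$ are constant. By Lemma \ref{Lem DPS}, the Banach representation dual to $(M/\fq M)[1/p]$ has an infinitesimal character. The dual of the reduction of such a representation is finite over $\FF\dd T$, by \cite{Sor1} and \cite[Thm.~1.1]{Zha}. So $(M_T/\fq M_T)[1/p]$ is finite-dimensional. This is absurd, as $M_T$ has full support in $\Spec\TT$.
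\end{proof}

For a product $\chi$ of powers of the $\alpha_\tau$, let $\cM_\chi$ be the coherent sheaf on $\fX$ attached to the $\chi$-coinvariants of $T$ in $M\oplus M'$. As a sheaf on $\fD$ it is free, with the basis of \S\ref{Sec Symbols}. Let $R$ denote its rank. The operators $\se_\tau$ and $\sff_\tau$ map $\cM_\chi$ to $\cM_{\chi\alpha_\tau}$ and $\cM_{\chi\alpha_\tau^{-1}}$. Their matrices have order $\leq1$, since $\nu_t\geq\log_pt-O(1)$ on a basis of $\fg$.

Let $J\subseteq\Sigma$ and fix integers $l_\tau\geq0$ for $\tau\in J$. If $\chi$ involves only the $\alpha_\tau$ with $\tau\notin J$, let $\cK_{J,\chi}$ be the quotient of $\cM_\chi$ by the images of $\se_\tau^{l_\tau+1}$ and $\sff_\tau^{l_\tau+1}$ for all $\tau\in J$. Let $\fZ_J$ be the reduced analytic Zariski closure in $\fX$ of the classical points whose weight is at most $l_\tau$ at each $\tau\in J$. Lemma \ref{Lem dim} gives $\dim\fZ_J\leq2d-2|J|$.

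\begin{lemma}\label{Lem sheaves}
\begin{enumerate}
\item $\cK_{J,\chi}$ is a sheaf on $\fZ_J$. It is locally free near each smooth point of $\fZ_J$ of local dimension $2d-2|J|$.
\item Let $J'=J\sqcup\{\tau\}$, $l=l_\tau$ and $\alpha=\alpha_\tau$. There is an exact sequence
\[
0\to\cK_{J,1}\xrightarrow{(\se_\tau^{l+1},-\sff_\tau^{l+1})}\cK_{J,\alpha^{l+1}}\oplus\cK_{J,\alpha^{-l-1}}\xrightarrow{(\sff_\tau^{l+1},\se_\tau^{l+1})}\cK_{J,1}\to\cK_{J',1}\to0.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The dual of the space of global sections of $\cK_{J,\chi}$ consists of locally analytic vectors. For $\tau\in J$, they generate under $\fg_\tau$ a sum of representations $\Sym^{2l'}$ with $l'\leq l_\tau$. We view them as vector-valued functions on $H$. Locally they are finite sums of matrix coefficients in the variables $\tau\in J$ times power series in the other variables. So they are limits of locally algebraic vectors of the weights defining $\fZ_J$. By (P3), they are killed by the global functions vanishing on $\fZ_J$. Since $\fX$ is quasi-Stein, $\cK_{J,\chi}$ is a sheaf on $\fZ_J$.

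Let $P_\chi$ be the quotient of $U(\fg)$ by the right ideal generated by the $\sh_\tau-d\chi(\sh_\tau)$, $\tau\in\Sigma$. For $\tau\in J$, the maps in (ii) define a complex $P_\chi\to P_{\chi\alpha^{l+1}}\oplus P_{\chi\alpha^{-l-1}}\to P_\chi$. The total complex over all $\tau\in J$ is exact in positive degrees, because its graded complex is the Koszul complex of the $\se_\tau^{l_\tau+1},\sff_\tau^{l_\tau+1}$.

Choose $t$ rational and such that each $\log g_i$ has a single dominant term. Then $\Lambda_t$ is flat over $U(\fg)$. Indeed, after extending scalars, comparison of graded rings shows that it is finite free over the $p$-adically completed enveloping algebra of a Lie lattice. Moreover $P_\chi\otimes_{U(\fg)}(M_t\oplus M'_t)$ is the direct sum of the coinvariants for the finite order twists of $\chi$ which lie in the relevant polydisc. Taking the untwisted summand, we obtain a free resolution of $\cK_{J,\chi}$ of length $2|J|$ over $\fD$. So $\cK_{J,\chi}$ has depth at least $2d-2|J|$, which gives (i). The resolution for $J'$ is the total complex of three resolutions for $J$, which gives (ii).
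\end{proof}

Fix a rational $t_0$ such that, for $t=t_0p^{-n}$, each $\log g_i$ has a single dominant term. Let $\fX_t\subseteq\fX$ be the preimage of $\fD_t$. These affinoids exhaust $\fX$, and $\fX_t\subseteq\fX^{(n+O(1))}$. For a Berkovich point $P$ of $\fX_t$, let $\cM_\chi(P)^\circ$ be the lattice spanned by our basis in the fibre of $\cM_\chi$ at $P$.

\begin{lemma}\label{Lem elliptic}
Let $P$ be a point of $\fX_t\widehat\otimes\Cp$ with $|s_\tau(P)|\leq1$ for $\tau\in J$. Suppose that its image in the reduction of $\fD_t$ has transcendence degree $>2d-2|J|$. If $n$ is large, then
\[
p^c\cM_1(P)^\circ\subseteq\sum_{\tau\in J}p^{n(l_\tau+1)}\Big(\se_\tau^{l_\tau+1}\cM_{\alpha_\tau^{-l_\tau-1}}(P)^\circ+\sff_\tau^{l_\tau+1}\cM_{\alpha_\tau^{l_\tau+1}}(P)^\circ\Big),
\]
where $c$ is independent of $n$ and $P$.
\end{lemma}

\begin{proof}
We argue for $M$, the case of $M'$ being identical. Over $\Cp$, the unit ball of $\Lambda_t$ reduces to a polynomial ring in $x,y,z$. The $2d$ elements $\log g_i$ with $g_i\notin T$ are orthogonal and have norms $\asymp p^n$. Once normalized, they reduce to $p$-powers of independent linear forms in $y,z$. Their span contains all the $\se_\tau,\sff_\tau$.

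Choose an orthonormal basis $Y_1,\dots,Y_{2|J|}$ of the span of the $\se_\tau,\sff_\tau$ with $\tau\in J$. Each $Y_i$ is a combination of the $p^n\se_\tau,p^n\sff_\tau$ with bounded coefficients. The reductions of the $Y_i$, together with the $x_j$, cut out a variety of dimension $2d-2|J|$. By assumption, the reduction of $P$ is not in its image under $(Q_j^q,Q_j'^q)_j$.

Let $\cP$ be the base change of $M_t$ from $\fD_t$ to the completed residue field of $P$, and $\cP^\circ$ its unit ball. Fix $h>\sum_{\tau\in J}l_\tau$. By Nakayama's lemma, the unit ball of $\cP_T$ is the sum of the images of $Y_{i_1}\cdots Y_{i_h}\cP^\circ$. The image of $\cP^\circ$ in $\cM_\chi(P)$ agrees with our lattice up to a bounded factor. Hence, up to a bounded factor, $\cM_1(P)^\circ$ lies in the sum of the images of $p^{nh}\mathbf m\cP^\circ$, where $\mathbf m$ runs over the monomials of degree $h$ in the $\se_\tau,\sff_\tau$, $\tau\in J$.

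Reordering $\mathbf m$ changes $p^{nh}\mathbf m$ by an operator of norm $O(p^{-n})$. Suppose that $\mathbf m$ contains both $\se_\tau$ and $\sff_\tau$. Move $\sff_\tau\se_\tau$ to the left, where it acts on $\cM_1(P)$ by $(s_\tau(P)-1)/4$. The contribution of $\mathbf m$ is then $O(p^{-n})$. Every other monomial can be made to begin with some $\se_\tau^{l_\tau+1}$ or $\sff_\tau^{l_\tau+1}$. For large $n$, Nakayama's lemma removes the error terms.
\end{proof}

\begin{lemma}\label{Lem step}
Let $Z$ be a component of $\fZ_J$ of dimension $2d-2|J|$, on which $\cK_{J,1}$ has generic rank $a>0$. Let $J'=J\sqcup\{\tau\}$. For a suitable $l_\tau$, there is a component $Z'\subseteq Z$ of $\fZ_{J'}$ of dimension $2d-2|J'|$, on which $\cK_{J',1}$ has generic rank at least $a/4$.
\end{lemma}

\begin{proof}
The classical points defining $\fZ_J$ which are smooth points of $\fZ_J$ are dense in $Z$. By Lemma \ref{Lem dim}, $s_\tau$ is not constant on $Z$. So we can choose such a point $x\in Z$ whose weight $l$ at $\tau$ is as large as we wish. Put $l_\tau=l$, $k=2l+1$ and $\alpha=\alpha_\tau$. Let $Y$ be the normalization of a component of $Z\cap\fX_{\tau,k}$ through $x$. It has dimension $2d-2|J'|+1$. By Lemma \ref{Lem dim}, some entry $u$ of $\cN_{\tau,k}$ is nonzero on $Y$. It has order $\leq4l+3$. It kills $\cK_{J',1}|_Y$ by Lemma \ref{Lem sheaves}(i), because it vanishes on $\fZ_{J'}\cap\fX_{\tau,k}$.

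Let $\cF=\cO_Y^R$. Each $\cK_{J,\chi}|_Y$ is a quotient of $\cF$. The relations come from generators of $\TT$ over $A$ and from the operators indexed by $J$. They are given by a matrix of order $\leq\omega$, with $\omega$ independent of $\chi$ and $l$. By Cramer's rule, there is a holomorphic matrix $\Xi_\chi$ of order $\leq R\omega$ whose generic kernel is that of $\cF\to\cK_{J,\chi}|_Y$. By Lemma \ref{Lem sheaves}(i), $\cK_{J,1}|_Y$ has generic rank $a$, so we may take $\Xi_1$ with $a$ rows. Let $\Psi=(\sff_\tau^{l+1},\se_\tau^{l+1}):\cF^2\to\cF$.

At a general point of $Y$, the sheaves in Lemma \ref{Lem sheaves}(ii) are locally free on $Z$ and the last one vanishes. So the sequence stays exact on fibres there. Now $\sff_\tau\se_\tau$ vanishes on $\cK_{J,\alpha^l}|_Y$, and $\se_\tau\sff_\tau$ vanishes on $\cK_{J,\alpha^{-l}}|_Y$. The image of the first map of the sequence therefore lies in $\ker\sff_\tau\oplus\ker\se_\tau$, which in turn lies in the kernel of the second map. So $\Xi_1\Psi$ has generic rank $a$, and has the same generic kernel as $\Xi_{\alpha^l}\sff_\tau\oplus\Xi_{\alpha^{-l}}\se_\tau$. Let $\Xi$ consist of $a$ generically independent rows of the latter matrix. It has order $\leq R\omega+1$, and there is a nonzero meromorphic function $\phi$ on $Y$ with
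\begin{equation}\label{Eq minors}
{\textstyle\bigwedge^a}(\Xi_1\Psi)=\phi\cdot{\textstyle\bigwedge^a}\Xi.
\end{equation}

Let $m$ be the maximum of the generic fibre dimensions of $\cK_{J',1}$ along the prime divisors of $Y$. At a prime divisor, $\Xi_1(\cF)/\Xi_1\Psi(\cF^2)$ is a quotient of $\cK_{J',1}|_Y$. It has at most $m$ generators and is killed by $u$, so its length is at most $m\ord(u)$. By (\ref{Eq minors}), this length is at least $\ord(\phi)-\ord(\bigwedge^a\Xi_1)$. As $Y$ is normal, the nonzero vector
\[
G\eqdef u^m\phi^{-1}{\textstyle\bigwedge^a}\Xi_1
\]
is holomorphic on $Y$.

Let $P$ be a point of the Shilov boundary of the part of $Y$ above $\fD_t$. This affinoid is finite over $\fD_t$, so the reduction of $P$ has transcendence degree $\dim Y>2d-2|J'|$. Lemma \ref{Lem elliptic} for $J'$ shows that $p^c\Xi_1(\cF^\circ)\subseteq p^{n(l+1)}\Xi_1\Psi(\cF^{2,\circ})$ at $P$. Taking $a$-th exterior powers and using (\ref{Eq minors}), we get
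\[
|G(P)|=O\Big(|u(P)|^m\,\big|{\textstyle\bigwedge^a}\Xi(P)\big|\,p^{-na(l+1)}\Big).
\]
The vector $G$ is nonzero, so by the maximum principle this bound cannot tend to $0$ as $n\to\infty$. Therefore
\[
a(l+1)\leq m(4l+3)+a(R\omega+1).
\]
Since $a$, $R$ and $\omega$ are independent of $l$ and $m$ is an integer, this forces $4m\geq a$ when $l$ is large. Let $Z'$ be the image in $\fX$ of a prime divisor attaining $m$. It lies in $\fZ_{J'}$ and has dimension $2d-2|J'|$, so it is a component of $\fZ_{J'}$.
\end{proof}

\begin{proposition}\label{Prop upper}
For each minimal prime $\fp$ of $\TT$ we have $\mu(\fp)+\mu'(\fp)\leq2\cdot4^dr(\fp)$.
\end{proposition}

\begin{proof}
Start with $J=\emptyset$ and a component of $\fX$ above $V(\fp)$. On it, $\cM_1$ has generic rank $p^{2d}(\mu(\fp)+\mu'(\fp))>0$, so it is a component of $\fZ_\emptyset$. Apply Lemma \ref{Lem step} $d$ times. We reach an isolated point $x$ of $\fZ_\Sigma$, which is a classical point on $V(\fp)$, with
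\[
\dim\cK_{\Sigma,1}(x)\geq4^{-d}p^{2d}(\mu(\fp)+\mu'(\fp)).
\]
This fibre is dual to a space of $T$-invariant locally algebraic vectors in the eigenspace of $x$. The zero weight space of $V_l$ is a line. So by (P3), the fibre has dimension at most $r(\fp)\dim(\pi_{x,v}\oplus\pi'_{x,v})^T$. By the theorem of Tunnell and Saito \cite{Tun}, \cite{Sai}, each character of $K(\Theta)^\times$ extending the central character occurs exactly once in $\pi_{x,v}\oplus\pi'_{x,v}$. Hence $\dim(\pi_{x,v}\oplus\pi'_{x,v})^T=[K(\Theta)^\times:K^\times T]=2p^{2d}$.
\end{proof}

\section{Global applications}\label{Sec Global}

In this section, we combine the two bounds and then pass to the closed point of $\Spec\TT$.

\begin{theorem}\label{Thm generic}
For each minimal prime $\fp$ of $\TT$ we have $\mu(\fp)=\mu'(\fp)=4^dr(\fp)$. Moreover $\mu(\pi)\geq4^dr(\fp)$ and $\dim_{\GL_2(K)}(\pi)=d$.
\end{theorem}

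\begin{proof}
Propositions \ref{Prop lower} and \ref{Prop upper} give $\mu'(\fp)\leq4^dr(\fp)\leq\mu(\fp)$ for all $\fp$. By (\ref{Eq total}), all these inequalities are equalities. The bound for $\mu(\pi)$ follows from the upper semicontinuity of the fibre dimension of the finite $\TT\dd T$-module $M$. In system (A), $\gr\pi^\vee$ is then finite and of positive rank over $\FF[x]$, so it has dimension $d$.
\end{proof}

Let $\mathcal Z(-)$ denote the $d$-dimensional cycle of a graded $\FF[x,y,z]$-module.

\begin{theorem}\label{Thm flat}
Assume (i)--(iv) of the introduction. Then $r\eqdef r(\fp)$ is independent of $\fp$, and the following hold.
\begin{enumerate}[label=(\alph*)]
\item $\pi^\vee$ is free over $\FF\dd T$ of rank $p^{2d}4^dr$. In particular $\dim_\FF\pi^{T^{p^n}}=4^dr\,p^{(n+2)d}$ for all $n\geq0$.
\item In either system (A) or (B), we have
\[
\mathcal Z(\gr\pi^\vee)=p^{2d}\,r\cdot\mathcal Z\big(\FF[x,y,z]/(Q_j,Q'_j)_j\big).
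\]
\item If $K$ is unramified, then $\dim_\FF\pi[\fm_{K_1}^n]\sim r(2p+2)^dn^d/d!$. If moreover $p>3$, each of the $2^d$ components of the characteristic cycle of \cite{BHHMS2} has multiplicity $2^dr$.
\end{enumerate}
\end{theorem}

\begin{proof}
We use the miracle flatness argument of \cite{GN}. Taylor--Wiles--Kisin patching at infinite level at $v$ (see \cite{CEGGPS} and \cite[\S8]{BHHMS1}) gives the following data:
\begin{itemize}[itemsep=0pt]
\item a power series ring $S_\infty$ over $\cO$, with augmentation ideal $\mathfrak a$;
\item an $S_\infty$-algebra $R_\infty$ of dimension $\dim S_\infty+2d$, with a surjection $R_\infty/\mathfrak a\to\TT$;
\item an $R_\infty\dd H$-module $M_\infty$, finite free over $S_\infty\dd H$, with $M_\infty/\mathfrak a\cong M$.
\end{itemize}
This construction needs no hypothesis at $v$. By (ii)--(iv), $R_\infty$ is a power series ring over $\cO$. The module $M_\infty$ is finite over $R_\infty\dd T$. By \S\ref{Sec Symbols}, it has a regular sequence of length $\dim R_\infty\dd T$, formed by the parameters of $S_\infty$, lifts of the $b_j,b_j'$, and the parameters of $\FF\dd T$. So it is free, by the Auslander--Buchsbaum formula. Hence $R_\infty/\mathfrak a=\TT$, and $M$ is free over $\TT\dd T$. By Theorem \ref{Thm generic}, its rank is $p^{2d}4^dr(\fp)$ for every $\fp$. This proves the first assertion and (a).

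Let $\ell=\dim_\FF\TT/(\varpi,b_j,b_j')_j$. The module $M/(\varpi,b_j,b_j')_j$ is a successive extension of $\ell$ copies of $\pi^\vee$. Its graded module is $\big(\FF[x,y,z]/(Q_j^q,Q_j'^q)_j\big)^N$, because the symbols form a regular sequence. Therefore
\[
\ell\cdot\mathcal Z(\gr\pi^\vee)=Nq^{2d}\,\mathcal Z\big(\FF[x,y,z]/(Q_j,Q'_j)_j\big).
\]
Comparing ranks over $\FF\dd T$ gives $\ell\,p^{2d}4^dr=N(2q)^{2d}$, and (b) follows.

Now let $K$ be unramified. In system (B), take $w(u)=p^{u-1}$ on the integers. By (b), the Hilbert--Samuel multiplicity of $\pi^\vee$ for these weights is
\[
p^{2d}r\prod_j\frac{\deg Q_j\cdot\deg Q'_j}{\deg x_j\cdot\deg y_j\cdot\deg z_j}.
\]
The Hilbert--Samuel multiplicity is monotone and homogeneous in the weights, hence continuous, so we may let $\delta\to0$. The weights of $x_j,y_j,z_j$ become $p,p^2,p^2$, and the formula becomes $r(2p+2)^d$. These are the weights induced on $\FF\dd H$ by the $\fm_{K_1}$-adic filtration, and the $\fm_{K_1}$-adic filtration of $\pi^\vee$ is good over $\FF\dd H$. This gives the first part of (c).

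Finally let $p>3$. In system (A), take $w(5/2)=p^2$ and $w(3)=2p^2$, which defines a strictly convex function. Then $\FF[x,y,z]$ is the subring generated by the $p^2$-th powers of the standard generators in the graded ring of the pro-$p$ Iwahori subgroup modulo its centre \cite[\S2.2]{Zha}. Restriction to this subring multiplies the multiplicity of each component by $p^{2d}$. The scheme $x_j^2-y_j^2=z_j^2=0$ has $2^d$ components, each of multiplicity $2^d$. So (b) gives the second part of (c).
\end{proof}

\end{document}
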